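\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fV}{\mathfrak V}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\Add}{\mathsf{Add}}
\newcommand{\Mul}{\mathsf{Mul}}
\newcommand{\Ax}{\mathsf{Ax}}
\newcommand{\rs}{\restriction}
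\newcommand{\num}[1]{\underline{#1}}
\newcommand{\ramp}[3]{\langle #1;\,#2,#3\rangle}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\near}{near}
\DeclareMathOperator{\SL}{SL}

\title{Quantifier reduction in II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
No computably presentable tracial von Neumann algebra with a type II$_1$ summand has a theory that admits reduction to boundedly many alternations of quantifiers. Each of these theories is Turing equivalent to true arithmetic. No II$_1$ factor, computably presentable or not, has a computable theory.
\end{abstract}
\maketitle

If a theory does not eliminate quantifiers, one may still hope that a bounded number of alternations of quantifiers suffices to express everything. For example, in a model complete theory existential formulas suffice. We show that for the familiar II$_1$ factors there is no such bound.

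Goldbring, Hart, and Sinclair proved in \cite{GHS} that the theory of the hyperfinite II$_1$ factor $R$ does not eliminate quantifiers. Farah extended this to all tracial von Neumann algebras with a type II$_1$ summand (\cite[Theorem~1]{Fa}). He also proved that type~I algebras have model complete theories, and conjectured the converse (\cite[\S4]{Fa}). Farah, Jekel, and Pi confirmed the conjecture for II$_1$ factors $N$ such that $M_2(N)$ embeds into $N^\cU$, and for direct integrals in which such factors occur with positive measure (\cite{FJP}).

These results rule out reduction to quantifier-free or to existential formulas. Higher levels were considered by Goldbring and Hart in \cite{GH}. They proved that true arithmetic computes $\Th(R)$, conjectured the converse (a case of \cite[Conjecture~5.9]{GH}), and observed that it would prevent $\Th(R)$ from being $\forall_n$-axiomatizable for any $n$. In \cite{GH2} they deduced from $\mathrm{MIP}^*=\mathrm{RE}$ that the universal theory of $R$ computes the halting problem. As far as we know, even the $\forall\exists$-axiomatizability of $\Th(R)$ had not been decided.

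Our main result treats all levels at once. Call a tracial von Neumann algebra \emph{computably presentable} if it is generated by a sequence of contractions such that an algorithm computes the trace of any given $*$-monomial in them to any given precision. Examples are $R$ and $L(\Gamma)$ for every group $\Gamma$ with solvable word problem, such as a free group or $\SL(n,\bbZ)$. No embeddability assumption is involved. The remaining terms are defined in \S\ref{S.QR}.

\begin{thm}\label{T.1}
Suppose that $N$ is a computably presentable tracial von Neumann algebra with a direct summand of type II$_1$. Then there is no $n$ such that $\Th(N)$ admits reduction of quantifiers to level $n$, or even an axiomatization at level $n$. Moreover, $\Th(N)$ is Turing equivalent to true arithmetic.
\end{thm}

Reduction to level $0$ is quantifier elimination, and model completeness implies reduction to level $1$. We thus obtain a strong form of Farah's conjecture for computably presentable algebras.

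\begin{cor}\label{C.1}
For a computably presentable tracial von Neumann algebra $N$ the following are equivalent: $N$ is of type I; $\Th(N)$ is model complete; $\Th(N)$ admits reduction of quantifiers to some level; $\Th(N)$ is axiomatizable at some level.
\end{cor}

The next two statements assume nothing about presentations. The first strengthens the failure of model completeness for embeddable factors. The second contains \cite[Theorem~1]{Fa} as the case in which no predicates are added.

\begin{cor}\label{C.2}
No $R^\cU$-embeddable II$_1$ factor has an $\forall\exists$-axiomatizable theory.
\end{cor}

\begin{thm}\label{T.2}
Suppose that $N$ is any tracial von Neumann algebra with a direct summand of type II$_1$. Then $\Th(N)$ is not computable, and no expansion of $N$ by predicates that are computable on matrices has a theory that admits elimination of quantifiers.
\end{thm}

The proofs do not use $\mathrm{MIP}^*=\mathrm{RE}$. The key lemma, in \S\ref{S.Approx}, says that four unitaries determine an approximate representation of an arbitrarily large finite group, with an error independent of the group. In \S\ref{S.Codes} we use it to code the finite initial segments of arithmetic in every II$_1$ factor. In \S\ref{S.Arith} we use it again to show that a computable presentation excludes infinite codes. The four statements above are proven at the end of that section. Two logical facts are proven in \S\ref{S.Proofs}, and \S\ref{S.Concluding} says what remains open.

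Several ingredients are adapted from elsewhere. Spectral gap was used to control relative commutants in \cite{Fa} and \cite{FJP}. Ando and Goldbring \cite{AG} define finite groups inside matrix algebras by means of a relative bicommutant and the Kac--Takesaki unitary, as we do in Lemma~\ref{L.Domain}; see also \cite{AT}. The estimate in that lemma is a form of the linearity test of \cite{BLR}. Lemma~\ref{L.Key} is an approximate version of the arguments for relative property~(T) in \cite{Bu} and \cite{Sh}, and Lemma~\ref{L.Tenn} is an analog of Tennenbaum's theorem (see \cite{Ka}).

For continuous model theory see \cite{BBHU} and \cite{FHS}. Algebras other than ultraproducts have separable preduals, all traces are denoted $\tau$, and $U(M)$ is the unitary group of $M$. We write $0^{(n)}$ for the $n$-th Turing jump of the empty set and $0^{(\omega)}$ for the degree of true arithmetic, $\Th(\bbN,+,\cdot)$.

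\section{Quantifier reduction in II$_1$ factors}\label{S.QR}

Variables range over the operator norm unit ball. The formulas of \emph{level $0$} are the quantifier-free ones. A formula has \emph{level $n+1$} if it is a continuous function of finitely many formulas $\inf_{\bar y}\varphi$ or $\sup_{\bar y}\varphi$, where $\varphi$ has level $n$ and $\bar y$ is a finite, possibly empty, tuple. Thus level $n$ includes all continuous combinations of $\forall_n$ and $\exists_n$ formulas.

\begin{definition}
The theory of $N$ \emph{admits reduction of quantifiers to level $n$} if every formula $\varphi(\bar x)$ is a uniform limit, on the unit ball of $N$, of formulas $\psi(\bar x)$ of level $n$. It is \emph{axiomatizable at level $n$} if every tracial von Neumann algebra that agrees with $N$ on all sentences of level $n$ is elementarily equivalent to $N$.
\end{definition}

A formula is \emph{effective} if it is built from the expressions $\re\tau(P(\bar x))$ and $\|P(\bar x)\|_2$, for $*$-polynomials $P$ over $\bbQ(i)$, using rational linear combinations, $\max$, $\min$, and quantifiers. At each level the effective formulas are uniformly dense. From an effective formula $\varphi$ one can compute a bound for it and a Lipschitz constant $L$ with respect to $\|\cdot\|_2$. Every contraction $x$ in a tracial von Neumann algebra is within $\|1-x^*x\|_2$ of a unitary, and therefore
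\[
\inf_{u\text{ unitary}}\varphi(u)=\inf_x\bigl(\varphi(x)+L\|1-x^*x\|_2\bigr).
\]
We may thus use quantifiers over unitaries in effective formulas.

As in \cite{GH}, an oracle \emph{computes} $\Th(N)$ if it computes the value $\sigma^N$ of any given effective sentence $\sigma$ to any given precision. The last sentence of Theorem~\ref{T.1} means that the oracles which compute $\Th(N)$ are exactly those which compute $0^{(\omega)}$. The following is essentially contained in \cite{GH}.

\begin{proposition}\label{P.Levels}
Let $N$ be a tracial von Neumann algebra.
\begin{enumerate}
\item\label{1.Levels} If $\Th(N)$ admits reduction of quantifiers to level $n$, then it is axiomatizable at level $n+2$.
\item\label{2.Levels} If $N$ is computably presentable, then $0^{(\omega)}$ computes $\Th(N)$. If in addition $\Th(N)$ is axiomatizable at level $n$, then $0^{(n)}$ computes it.
\end{enumerate}
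\end{proposition}

Write $N=\int^\oplus N_\omega\,d\bbP(\omega)$ for the central decomposition of $N$, where the probability measure $\bbP$ is given by $\tau$. Each $N_\omega$ is a matrix algebra or a II$_1$ factor. Given a sequence of contractions that generates $N$, let $(g_k)$ enumerate the unitaries $\exp(ih)$, for the self-adjoint $*$-polynomials $h$ over $\bbQ(i)$ in these generators. By Kaplansky's density theorem, $(g_k)$ is $\|\cdot\|_2$-dense in $U(N)$, and $(g_k(\omega))$ is dense in $U(N_\omega)$ for almost all $\omega$. The averages $(g_k+g_l)/2$ are then dense in the unit balls. In particular, the value of a formula in $N_\omega$ at a tuple from $N$ is measurable in $\omega$. If the generators witness computable presentability, then the traces of $*$-monomials in the $g_k$ are uniformly computable.

The next statement is an effective version of a fact about direct integrals; compare \cite{FG} and \cite{GJ}.

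\begin{proposition}\label{P.Fibers}
From an effective formula $\varphi(\bar x)$ and a rational $\varepsilon>0$ one can compute an effective formula $\tilde\varphi(\bar x)$ such that for all $N$ and all $\bar a$ in its unit ball
\[
\Bigl|\tilde\varphi^N(\bar a)-\int\varphi^{N_\omega}(\bar a(\omega))\,d\bbP(\omega)\Bigr|\leq\varepsilon .
\]
\end{proposition}

It remains to explain Theorem~\ref{T.2}. Let $p$ be the unit of the type II$_1$ part of $N$, and fix a unital copy of $R=\overline{\bigcup_k M_{2^k}(\bbC)}$ in $pN$. A \emph{predicate} is a real-valued function on a finite power of $N$ that is bounded and uniformly $\|\cdot\|_2$-continuous on operator norm balls. It is \emph{computable on matrices} if an algorithm computes, to any precision, its values at tuples from $\bigcup_k M_{2^k}(\bbQ(i))+\bbQ(i)(1-p)$. It need not be definable.

\section{Approximate representations}\label{S.Approx}

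For $m\geq1$ let $V_m$ be the vector space over the two-element field $\bbF_2$ with basis $e_i,f_i$, for $0\leq i<m$. Define its automorphisms $\alpha_1,\alpha_2,\alpha_3$ by
\begin{align*}
\alpha_1e_i&=f_i,&\alpha_2e_i&=e_i+f_i,&\alpha_3e_i&=e_{i+1\bmod m},\\
\alpha_1f_i&=e_i,&\alpha_2f_i&=f_i,&\alpha_3f_i&=f_i .
\end{align*}
Let $H_1=H_2=V_m$, and let $H_3$ be the span of the basis vectors other than $e_{m-1}$. Averages over finite groups are denoted $\bbE$.

Let $M$ be a tracial von Neumann algebra and $\eta\geq0$. A map $v\mapsto x_v$ from $V_m$ into $U(M)$ is an \emph{$\eta$-representation} if $\|x_{v+w}-x_vx_w\|_2\leq\eta$ for all $v,w$. It is an \emph{$\eta$-system over} a tuple of unitaries $\bar u=(u_0,u_1,u_2,u_3)$ if in addition
\[
\|x_{e_0}-u_0\|_2\leq\eta,\qquad \|u_jx_vu_j^*-x_{\alpha_jv}\|_2\leq\eta\quad\text{for }j=1,2,3\text{ and }v\in H_j .
\]

\begin{lemma}\label{L.Key}
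If $x,y\colon V_m\to U(M)$ are $\eta$-systems over the same $\bar u$, then $\|x_v-y_v\|_2\leq40\sqrt\eta$ for all $v\in V_m$.
\end{lemma}

\begin{proof}
We may assume $\eta\leq1$. Let $F(v)=x_vy_v^*$. Then
\begin{align}
\|F(w+v)-x_wF(v)y_w^*\|_2&\leq2\eta\quad\text{for }v,w\in V_m,\label{Eq.F1}\\
\|F(\alpha_jv)-u_jF(v)u_j^*\|_2&\leq2\eta\quad\text{for }v\in H_j.\label{Eq.F2}
\end{align}
For a subgroup $H$ of $V_m$ and $G\colon H\to U(M)$, let
\[
\nu_G(\xi)=\|\bbE_{h\in H}\,\xi(h)G(h)\|_2^2\qquad\text{for }\xi\in\hat H.
\]
By Parseval's identity this is a probability measure on the dual group $\hat H$. It does not change if $G$ is multiplied on either side by a constant unitary. For $Z\subseteq\hat H$, the number $\nu_G(Z)^{1/2}$ is the norm of the image of $G$ under an orthogonal projection of $L^2(H;L^2(M))$ that depends only on $Z$. Hence if $G$ and $G'$ are uniformly $2\eta$-close, then $\nu_G$ and $\nu_{G'}$ are \emph{$4\eta$-close}, meaning that they differ by at most $4\eta$ on every set.

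Let $\chi$ be a random character of $V_m$ with distribution $\mu=\nu_F$. By Parseval's identity applied to $w\mapsto\bbE_{h\in H}\,\xi(h)F(w+h)$, the distribution of $\chi\rs H$ is the average over $w\in V_m$ of the measures $\nu_{F(w+\cdot)\rs H}$. By \eqref{Eq.F1} it is $4\eta$-close to $\nu_{F\rs H}$. Apply this to $H_j$ and to $\alpha_jH_j$, and use \eqref{Eq.F2}. With $\varepsilon=12\eta$ we obtain that
\begin{equation}\label{Eq.TV}
\chi\rs H_j\text{ and }(\chi\circ\alpha_j)\rs H_j\text{ have $\varepsilon$-close distributions.}
\end{equation}
Also, $4\mu\{\chi(v)=-1\}=\bbE_w\|F(w+v)-F(w)\|_2^2$. By \eqref{Eq.F1}, each $\|F(w+v)-F(w)\|_2$ is within $2\eta$ of $\|F(v)-1\|_2=\|x_v-y_v\|_2$, and so
\begin{equation}\label{Eq.v}
\bigl|\,2\mu\{\chi(v)=-1\}^{1/2}-\|x_v-y_v\|_2\bigr|\leq2\eta .
\end{equation}
In particular $\mu\{\chi(e_0)=-1\}\leq4\eta^2\leq\varepsilon$.

Let $o(\chi)$ be the least $i$ with $\chi(e_i)=-1$ and let $o'(\chi)$ be the least $i$ with $\chi(f_i)=-1$, with value $\infty$ if there is no such $i$. The same definition applies to characters of $H_3$. For $k\in\bbZ$ let
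\[
G_k=\{\chi\in\hat V_m\mid o(\chi)=o'(\chi)+k<\infty\},
\]
and let $Z_k\subseteq\hat H_3$ be defined by the same condition. If $\chi\in G_{k+1}$ and $\chi(e_0)=1$, then $(\chi\circ\alpha_3)\rs H_3\in Z_k$. If $\chi\rs H_3\in Z_k$, then $\chi\in G_k$. Hence \eqref{Eq.TV} gives $\mu(G_{k+1})\leq\mu(G_k)+2\varepsilon$. With $\gamma=\mu(G_0)$, we get
\[
\mu\{o<o'\}\geq\mu(G_{-1})+\mu(G_{-2})\geq2\gamma-6\varepsilon .
\]
On the other hand, $o'(\chi)<o(\chi)$ implies $\chi\circ\alpha_2\in G_0$, and $\alpha_1$ exchanges $o$ and $o'$. So \eqref{Eq.TV} gives
\[
\mu\{o'<o\}\leq\gamma+\varepsilon,\qquad\mu\{o<o'\}\leq\gamma+2\varepsilon .
\]
It follows that $\gamma\leq8\varepsilon$ and $\mu\{\chi\neq1\}\leq3\gamma+3\varepsilon\leq324\eta$. By \eqref{Eq.v}, $\|x_v-y_v\|_2\leq36\sqrt\eta+2\eta$.
\end{proof}

We also need a stability result of Gowers--Hatami type (\cite{GoHa}), combined with Fell absorption. We derive it from \cite[Theorem~1.2]{dlS}: if $a_1,\dots,a_l\in M$ are positive, $\sum_ia_i=1$, and $\sum_i\tau(a_i^2)>1-\varepsilon$, then there are projections $p_i\in M$ with $\sum_ip_i=1$ and $\sum_i\|a_i-p_i\|_2^2<9\varepsilon$.

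\begin{lemma}\label{L.Fell}
Suppose that $M$ is a II$_1$ factor, $0<\eta\leq1/4$, $z\colon V_m\to U(M)$ is an $\eta$-representation, and $x\colon V_m\to U(M)$ is a representation with $\tau(x_v)=0$ for $v\neq0$. Then there are unitaries $b_1,b_2\in M$ such that for all $v$
\[
\|z_v-b_1x_vb_1^*\,b_2x_vb_2^*\|_2\leq10\sqrt\eta .
\]
\end{lemma}

\begin{proof}
For $\chi\in\hat V_m$ let $a_\chi=|\bbE_v\,\chi(v)z_v|^2$. Then $\sum_\chi a_\chi=1$, and
\[
\tilde z_v:=\textstyle\sum_\chi\chi(v)a_\chi=\bbE_w\,z_w^*z_{w+v}
\]
is within $\eta$ of $z_v$. Thus $\sum_\chi\tau(a_\chi^2)=\bbE_v\|\tilde z_v\|_2^2>1-2\eta$. Let $p_\chi$ be the projections provided by the quoted theorem and let $\pi(v)=\sum_\chi\chi(v)p_\chi$. This is a representation and $\bbE_v\|\tilde z_v-\pi(v)\|_2^2<18\eta$. For all $v$ and $w$ we have
\[
\|z_v-\pi(v)\|_2\leq\eta+\|z_w-\pi(w)\|_2+\|z_{w+v}-\pi(w+v)\|_2 .
\]
Averaging over $w$ gives $\|z_v-\pi(v)\|_2\leq3\eta+2\sqrt{18\eta}\leq10\sqrt\eta$.

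Split each $p_\chi$ into projections $p_{\chi,\xi}$, for $\xi\in\hat V_m$, of equal trace, and let $\rho(v)=\sum_{\chi,\xi}\xi(v)p_{\chi,\xi}$. In each of the representations $\pi\rho$ and $\rho$, every character has a spectral projection of trace $1/|V_m|$. Since $M$ is a factor, both are unitarily conjugate to $x$. Their pointwise product is $\pi$.
\end{proof}

\section{Discrete structures associated to II$_1$ factors}\label{S.Codes}

We regard $\bbN$ and its initial segments as structures with two ternary relations $\Add$ and $\Mul$, the graphs of addition and multiplication. Fix disjoint computably enumerable sets $A,B\subseteq\bbN$ such that no computable set includes $A$ and is disjoint from $B$. Every computably enumerable set is Diophantine (\cite{Ma}), so these sets are defined in $\bbN$ by existential formulas $A(x)$ and $B(x)$ in the language $\{\Add,\Mul\}$.

Let $K$ be the discrete relational language with symbols for equality, for the graphs of $+,\alpha_1,\alpha_2,\alpha_3$, for the singleton $\{e_0\}$, and four more ternary symbols $\sT,\Add,\Mul,\sS$. We use functional notation where convenient. Let $\fV_m$ be the $K$-structure on $V_m$ in which each of the last four symbols $\sP$ is interpreted by the condition $\Phi_\sP(v,v',v'')=1$. Here $\Phi_\sP$ is the trilinear form whose value at a triple of basis vectors is $1$ exactly in the following cases.
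\begin{itemize}
\item For $\sT$: the three vectors are equal.
\item For $\Add$ and $\Mul$: the triple is $(e_i,e_j,e_k)$ with $i+j=k$, respectively $ij=k$.
\item For $\sS$: the triple is $(e_i,e_i,e_i)$ and $A(i)$ holds in $\{0,\dots,m-1\}$.
\end{itemize}
Let $I(v)$ be the formula
\[
\alpha_2v\neq v\ \wedge\ \forall v'\forall v''\bigl(\sT(v,v',v'')\leftrightarrow(\sT(v,v',v')\wedge\sT(v,v'',v''))\bigr).
\]
It defines $\{e_0,\dots,e_{m-1}\}$ in $\fV_m$. Indeed, the second conjunct holds for basis vectors, and it fails if the support of $v$ contains distinct basis vectors $v'$ and $v''$. We write $\theta^I$ for the relativization of a formula $\theta$ to $I$.

Let $\Ax$ be the $K$-sentence asserting the following.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The universe is an abelian group under $+$ satisfying $x+x=0$, the $\alpha_j$ are endomorphisms, and $e_0$ names a single element.
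\item\label{A2} For $x\in I$: $\alpha_1\alpha_1x=x$, $\alpha_2x=x+\alpha_1x$, and $\alpha_2\alpha_1x=\alpha_3\alpha_1x=\alpha_1x$.
\item\label{A3} The relation $x\leq y$ given by $(\exists z\in I)\,\Add(x,z,y)$ linearly orders $I$, with least element $e_0$. Every non-maximal $x\in I$ has immediate successor $\alpha_3x$.
\item\label{A4} For $x,z\in I$: $\Add(x,e_0,z)\leftrightarrow z=x$ and $\Mul(x,e_0,z)\leftrightarrow z=e_0$. If $y'$ is the successor of $y$ in $I$, then $\Add(x,y',z)$ holds exactly when $z$ is the successor of some $z_0\in I$ with $\Add(x,y,z_0)$, and $\Mul(x,y',z)$ holds exactly when $\Mul(x,y,z_0)$ and $\Add(z_0,x,z)$ for some $z_0\in I$.
\item\label{A5} For $x\in I$: $A^I(x)\to\sS(x,x,x)$ and $B^I(x)\to\neg\sS(x,x,x)$.
\end{enumerate}
Every $\fV_m$ satisfies $\Ax$. In any model of $\Ax$, the elements $\num i=\alpha_3^ie_0$, for natural numbers $i<|I|$, form an initial segment of $I$. By \ref{A4} and induction, $\Add$ and $\Mul$ have their usual meaning on this segment. Existential formulas pass from substructures to extensions. Hence by \ref{A5},
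\begin{equation}\label{Eq.Sep}
\text{if $I$ is infinite, then $\sS(\num i,\num i,\num i)$ holds for $i\in A$ and fails for $i\in B$.}
\end{equation}
Moreover, in every model of $\Ax$,
\begin{equation}\label{Eq.Sep2}
\text{if $i\in B$ and $i<|I|$, then $A^I(\num i)$ fails.}
\end{equation}
For finite $I$ this is because $A\cap B=\emptyset$, and for infinite $I$ it follows from \eqref{Eq.Sep} and \ref{A5}.

We now interpret $K$-structures in a tracial von Neumann algebra $M$. Until the end of \S\ref{S.Arith}, all variables of continuous formulas range over unitaries. The parameter of the interpretation is a tuple
\[
c=(u_0,u_1,u_2,u_3,\ t_1,t_2,t_3,\ s_\sT,s_\Add,s_\Mul,s_\sS).
\]
To every symbol $\sP$ of $K$ we associate a word $W_\sP(\bar x,c)$. For $x=y$, $x+y=z$, $\alpha_jx=y$, and $x=e_0$ these are
\[
xy^*,\qquad xyz^*,\qquad u_jxu_j^*y^*,\qquad xu_0^*,
\]
respectively. For the other four symbols, with $(a,b)=aba^*b^*$, let
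\[
W_\sP(x,y,z,c)=-\bigl(x,(t_2yt_2^*,(t_3zt_3^*,s_\sP))\bigr).
\]
Let $\ell_\sP(\bar x,c)=\|W_\sP(\bar x,c)-1\|_2$. The variables $\bar x$ occur at most $14$ times in total in $W_\sP$, so moving each of them by at most $\gamma$ changes $\ell_\sP$ by at most $14\gamma$. The domain will be defined by (here $[x,z]=xz-zx$)
\[
D(x,c)=\|t_1xt_1^*-xt_2xt_2^*\|_2+\sup_z\Bigl(\|[x,z]\|_2^2-3200\max_{0\leq j\leq3}\|[u_j,z]\|_2\Bigr).
\]
Both summands are nonnegative. Fix $\delta=10^{-8}$ and a rational $r>0$ such that $3(3r)^{1/4}\leq\delta/28$.

Suppose that $M$ is a II$_1$ factor, and fix a unital copy of $\mathcal B(\ell_2(V_m))^{\otimes3}$ in $M$. Let $\lambda_v$ be the translation by $v$ on $\ell_2(V_m)$ and let $x_v=\lambda_v\otimes1\otimes1$. The associated \emph{standard tuple of size $m$} is defined as follows. Let $u_0=x_{e_0}$. For $j=1,2,3$ let $u_j$ permute the basis of the first tensor factor by $\alpha_j$. Let $t_1$ permute the basis of $\ell_2(V_m^3)$ by $(v,v',v'')\mapsto(v,v+v',v'')$. Let $t_2$ and $t_3$ exchange the first tensor factor with the second and the third, respectively. Let $s_\sP$ be the multiplication by $(-1)^{\Phi_\sP}$.

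Taking the group commutator of $s_\sP$ with the translation by $v''$ in the third variable substitutes $v''$ for that variable in $\Phi_\sP$. Repeating this twice gives $W_\sP(x_v,x_{v'},x_{v''},c)=-(-1)^{\Phi_\sP(v,v',v'')}$. Since the $x_v$ are orthonormal, for every symbol $\sP$ of $K$ we have
\begin{equation}\label{Eq.Std}
\ell_\sP(x_{\bar v},c)=0\text{ if }\fV_m\models\sP(\bar v),\qquad\ell_\sP(x_{\bar v},c)\geq\sqrt2\text{ otherwise.}
\end{equation}

\begin{lemma}\label{L.Domain}
If $c$ is a standard tuple, then $D(x_v,c)=0$ for all $v$, and every unitary $x$ with $D(x,c)\leq3r$ is within $\delta/28$ of some $x_v$.
\end{lemma}

\begin{proof}
For $\chi\in\hat V_m$ let $m_\chi$ be the multiplication by $\chi$. We suppress the third tensor factor. The operators $\lambda_vm_\chi$ form an orthonormal basis of $\mathcal B(\ell_2(V_m))$, and
\begin{equation}\label{Eq.Copy}
t_1(\lambda_vm_\chi\otimes1)t_1^*=\lambda_vm_\chi\otimes\lambda_v .
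\end{equation}
So the first summand of $D(x_v,c)$ vanishes. If $z$ is a unitary and $\eta=\max_j\|[u_j,z]\|_2$, then $(x_v)$ and $(zx_vz^*)$ are $2\eta$-systems over $\bar u$. By Lemma~\ref{L.Key}, $\|[x_v,z]\|_2^2\leq3200\eta$, so the second summand vanishes as well.

Suppose that $D(x,c)\leq\gamma:=3r$. Let $y$ be the conditional expectation of $x$ onto the first tensor factor. Since $M$ is a factor, $y$ is in the closed convex hull of the $zxz^*$, for unitaries $z$ commuting with the first tensor factor. Such $z$ commute with all $u_j$, and therefore $\|x-y\|_2\leq\sqrt\gamma$. We have $\re\langle t_1xt_1^*,xt_2xt_2^*\rangle\geq1-\gamma^2/2$. Replace the three occurrences of $x$ by $y$, and write $y=\sum a_{v,\chi}\lambda_vm_\chi$. By \eqref{Eq.Copy},
\[
1-4\sqrt\gamma\leq\re\langle t_1(y\otimes1)t_1^*,y\otimes y\rangle=\sum_{v,\chi}|a_{v,\chi}|^2\re a_{v,1}.
\]
Since $\sum|a_{v,\chi}|^2\leq1$, some $v$ satisfies $\re\tau(x_v^*x)=\re a_{v,1}\geq1-4\sqrt\gamma$. Then $\|x-x_v\|_2\leq3\gamma^{1/4}\leq\delta/28$.
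\end{proof}

For a formula $\varphi$ and rationals $a<b$ let
\[
\ramp\varphi ab=\min\bigl(1,\max(0,(b-\varphi)/(b-a))\bigr).
\]
This is $1$ if $\varphi\leq a$ and $0$ if $\varphi\geq b$. Let $d(x,c)=\ramp{D(x,c)}r{2r}$ and $X_c=\{x\in U(M)\mid d(x,c)>0\}$. Translate each $K$-formula $\varphi(\bar x)$ into a $[0,1]$-valued effective formula $\varphi^*(\bar x,c)$ by
\begin{gather*}
\sP^*=\ramp{\ell_\sP}\delta1,\qquad(\neg\varphi)^*=1-\varphi^*,\qquad(\varphi\wedge\psi)^*=\min(\varphi^*,\psi^*),\\
(\exists y\,\varphi)^*=\sup_y\min(d(y,c),\varphi^*).
\end{gather*}
These operations do not increase Lipschitz constants, so all the $\varphi^*$ have a common Lipschitz constant in $c$.

\begin{lemma}\label{L.Codes}
There is a $[0,1]$-valued effective formula $\val(c)$ such that, in every tracial von Neumann algebra, $\val(c)>0$ implies the following.
\begin{enumerate}
\item\label{1.Codes} For all $\sP$ and $\bar x$ in $X_c$, either $\ell_\sP(\bar x,c)<\delta$ or $\ell_\sP(\bar x,c)>1$.
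\item\label{2.Codes} The relation $\|x-y\|_2<\delta$ is an equivalence relation on $X_c$, and every class contains some $x$ with $d(x,c)=1$.
\item\label{3.Codes} The conditions $\ell_\sP<\delta$ define a $K$-structure $\fA_c$ on the set of classes. For $\bar x$ in $X_c$, the number $\varphi^*(\bar x,c)$ is the truth value, $0$ or $1$, of $\varphi$ at the classes of $\bar x$.
\item\label{4.Codes} $\fA_c\models\Ax$.
\end{enumerate}
If $c$ is a standard tuple of size $m$, then $\val(c)=1$ and $v\mapsto x_v$ induces an isomorphism of $\fV_m$ onto $\fA_c$.
\end{lemma}

\begin{proof}
Let $\Delta(c)$ be the maximum of the two formulas
\begin{gather*}
\max_\sP\sup_{\bar x}\min\bigl(3r-\max_iD(x_i,c),\ \ell_\sP(\bar x,c)-\tfrac\delta2,\ \tfrac54-\ell_\sP(\bar x,c)\bigr),\\
\sup_x\min\bigl(3r-D(x,c),\ \inf_y\max(D(y,c),\|x-y\|_2-\tfrac\delta2)\bigr),
\end{gather*}
and let $\val(c)=\min(\ramp{\Delta(c)}0r,\Ax^*(c))$.

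Suppose $\Delta(c)<r$. On $X_c$ we have $3r-D>r$. Since $r<\delta/2$, the first formula gives \eqref{1.Codes}. The second shows that every $x\in X_c$ is at distance less than $\delta$ from some $y$ with $d(y,c)=1$. By \eqref{1.Codes} for the equality symbol and $2\delta<1$, we get \eqref{2.Codes}. By \eqref{1.Codes} and $15\delta<1$, the conditions $\ell_\sP<\delta$ depend only on the classes. The rest of \eqref{3.Codes} follows by induction on $\varphi$, where a witness for an existential quantifier is chosen with $d=1$. If also $\Ax^*(c)>0$, then \eqref{4.Codes} follows.

If $c$ is standard, then Lemma~\ref{L.Domain} and \eqref{Eq.Std} show that on tuples with $D\leq3r$ we have either $\ell_\sP\leq\delta/2$ or $\ell_\sP>5/4$. By the same lemma the second formula is at most $0$. Thus $\Delta(c)\leq0$ and $\fA_c\cong\fV_m$, and hence $\val(c)=1$.
\end{proof}

A tuple $c$ with $\val(c)>0$ is a \emph{code}. Let $I_c$ be the set defined by $I$ in $\fA_c$. The code is \emph{finite} or \emph{infinite} according to whether $I_c$ is, and the \emph{rank} of a finite code is $|I_c|-1$. In a II$_1$ factor, every natural number is the rank of a standard code.

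\section{Arithmetic in II$_1$ factors}\label{S.Arith}

By compactness, every ultrapower of a II$_1$ factor contains infinite codes. A computable presentation excludes them.

\begin{lemma}\label{L.Tenn}
If $N$ is computably presentable, then for almost every $\omega$ all codes in $N_\omega$ are finite.
\end{lemma}

\begin{proof}
Suppose otherwise. The translations of the sentences `$|I|\geq m$' have a common Lipschitz constant and are $\{0,1\}$-valued on the open set of codes. So the set of infinite codes is open in every algebra. Hence there is a tuple $c$ from the sequence $(g_k)$ of \S\ref{S.QR} such that the measurable set
\[
\Omega=\{\omega\mid c(\omega)\text{ is an infinite code in }N_\omega\}
\]
has positive measure. Let $p$ be the corresponding central projection, and equip $pN$ with the normalized trace. We will separate $A$ and $B$ by a computable set. Abbreviate $W_\sS(x,x,x,c)$ by $W(x)$, in $N$ as well as in $pN$ and in the fibers.

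Fix $i\in\bbN$ and let $m=i+1$. For $\omega\in\Omega$, let $h\colon V_m\to\fA_{c(\omega)}$ be the group homomorphism with $h(e_k)=\num k$ and $h(f_k)=\alpha_1\num k$. By \ref{A1}--\ref{A3}, $h\circ\alpha_j=\alpha_j\circ h$ on $H_j$. Representatives $x_v(\omega)$ of the classes $h(v)$ therefore form a $\delta$-system over $\bar u(\omega)$, with all inequalities strict. By \eqref{Eq.Sep}, $\|W(x_{e_i}(\omega))-1\|_2$ is less than $\delta$ if $i\in A$ and greater than $1$ if $i\in B$. These finitely many strict inequalities can also be satisfied by a tuple from $(g_k(\omega))$, and taking the first such tuple is a measurable choice. We obtain a $\delta$-system $(x_v)$ in $pN$ over $p\bar u$ such that, in $pN$,
\begin{equation}\label{Eq.Test}
\|W(x_{e_i})-1\|_2\leq\delta\text{ if }i\in A,\qquad\|W(x_{e_i})-1\|_2\geq1\text{ if }i\in B .
\end{equation}

Independently of $i$, fix a $\bbQ(i)$-linear combination $q$ of the $g_k$ whose $\|\cdot\|_2$-distance from $p/\|p\|_2$ is less than $\delta/2$. If $a\in N$ has operator norm at most $2$, then $\|qa\|_2$ differs by less than $\delta$ from the $2$-norm of $pa$ in $pN$.

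The algorithm is as follows. On input $i$, search for a family $(y_v)_{v\in V_m}$ from $(g_k)$ such that $\|qa\|_2<3\delta$ for each of the finitely many differences $a$ occurring in the definition of a system over $\bar u$. These norms are computable. The search terminates, because any sufficiently good approximation to $(x_v+1-p)$ qualifies. For the family found, $(py_v)$ is a $4\delta$-system over $p\bar u$. By Lemma~\ref{L.Key}, $py_{e_i}$ is within $80\sqrt\delta=0.008$ of $x_{e_i}$ in $pN$. By \eqref{Eq.Test} and $14\cdot0.008+2\delta<1/4$, the computable number $\|q(W(y_{e_i})-1)\|_2$ is less than $1/4$ if $i\in A$ and greater than $3/4$ if $i\in B$. Compute a rational approximation to it within $1/4$, and accept $i$ if the approximation is less than $1/2$. This algorithm halts on every input and separates $A$ from $B$, a contradiction.
\end{proof}

Next we compare different codes.

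\begin{lemma}\label{L.Compare}
There is a $[0,1]$-valued effective formula $\Eq(c,c',a)$ with the following property. Suppose that $c$ and $c'$ are codes in a II$_1$ factor, $a\in X_{c'}$ represents an element of $I_{c'}$, and $J$ is the set of all elements of $I_{c'}$ that are less than or equal to it.
\begin{enumerate}
\item\label{1.Compare} If $\Eq(c,c',a)>0$, then $|I_c|=|J|$.
\item\label{2.Compare} If $c'$ is standard and $|I_c|=|J|$, then $\Eq(c,c',a)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
With new variables $b_1,b_2$, let
\begin{align*}
\iota(x)&=\min(d(x,c),I^*(x,c)),\\
\iota'(y)&=\min\bigl(d(y,c'),(I(y)\wedge y\leq a)^*(y,a,c')\bigr),\\
f(y)&=b_1yb_1^*\,b_2yb_2^*,\\
\near(x,y)&=\ramp{\|x-f(y)\|_2}{\tfrac1{10}}{\tfrac15}.
\end{align*}
Let $\Eq$ be the supremum over $b_1,b_2$ of the minimum of the three formulas
\begin{gather*}
\inf_y\max\bigl(1-\iota'(y),\ \sup_x\min(\iota(x),\near(x,y))\bigr),\\
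\inf_x\max\bigl(1-\iota(x),\ \sup_y\min(\iota'(y),\near(x,y))\bigr),\\
\inf_{y,y'}\max\bigl(1-\iota'(y),\,1-\iota'(y'),\,(y=y')^*,\,1-\ramp{\|f(y)-f(y')\|_2}{\tfrac12}{\tfrac34}\bigr).
\end{gather*}

\eqref{1.Compare} Fix $b_1,b_2$ for which all three are positive. Call a class in $I_c$ and a class in $J$ \emph{matched} if they have representatives $x,y$ with $\|x-f(y)\|_2<1/5$. The first two formulas, applied to representatives with $d=1$, show that every class on either side is matched. The map $f$ is $2$-Lipschitz. Two classes in $I_c$ matched to the same class thus have representatives at distance less than $2/5+2\delta$, and they are equal. If two classes in $J$ are matched to the same class, then all their representatives $y,y'$ satisfy $\|f(y)-f(y')\|_2<2/5+5\delta<1/2$, and they are equal by the third formula. So the matching is a bijection.

\eqref{2.Compare} Let $c'$ have size $m$, with associated representation $(x_v)$, and let $n$ be the rank of $c$. Then $J$ consists of the classes of $x_{e_0},\dots,x_{e_n}$. Choose a group homomorphism $h\colon V_m\to\fA_c$ with $h(e_i)=\num i$ for $i\leq n$. Representatives $z_v$ of the classes $h(v)$ form a $\delta$-representation. Lemma~\ref{L.Fell} gives $b_1,b_2$ with $\|z_v-f(x_v)\|_2\leq10^{-3}$ for all $v$. Therefore $\near(x,y)=1$ whenever $x$ is in the class of $z_{e_i}$ and $y$ is in the class of $x_{e_i}$. So the first two formulas have value $1$. The third has value $1$ because $\|z_{e_i}-z_{e_j}\|_2>1$ for distinct $i,j\leq n$.
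\end{proof}

For a formula $\theta(a_1,\dots,a_k)$ in the language $\{\Add,\Mul\}$, let $\hat\theta$ be the $K$-formula $\theta^I(\bar a)\wedge\bigwedge_jI(a_j)$, and let
\[
\Theta_\theta(c_1,\dots,c_k)=\sup_{c',\bar a}\ \min_{1\leq j\leq k}\min\bigl(\val(c'),\,d(a_j,c'),\,\hat\theta^*(\bar a,c'),\,\Eq(c_j,c',a_j)\bigr).
\]

\begin{lemma}\label{L.Theta}
Suppose that $c_1,\dots,c_k$ are finite codes of ranks $n_1,\dots,n_k$ in a II$_1$ factor. If $\theta$ is quantifier-free, then $\Theta_\theta(\bar c)$ is the truth value of $\theta(\bar n)$ in $\bbN$. Also, $\Theta_A(c_1)=1$ if $n_1\in A$, and $\Theta_A(c_1)=0$ if $n_1\in B$.
\end{lemma}

\begin{proof}
Suppose that $\theta$ is quantifier-free or existential and that $\theta(\bar n)$ holds in $\bbN$. Then it holds in $\{0,\dots,m-1\}$ for a large $m$. By Lemma~\ref{L.Compare}\eqref{2.Compare}, a standard $c'$ of size $m$ and $a_j=x_{e_{n_j}}$ witness $\Theta_\theta(\bar c)=1$.

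Conversely, suppose that $c'$ and $\bar a$ witness $\Theta_\theta(\bar c)>0$. Then $c'$ is a code, and by Lemma~\ref{L.Compare}\eqref{1.Compare} each $a_j$ represents $\num{n_j}$. Thus $\theta^I(\num{n_1},\dots,\num{n_k})$ holds in $\fA_{c'}$. For quantifier-free $\theta$ this means that $\theta(\bar n)$ holds in $\bbN$. For $\theta=A$ it implies $n_1\notin B$ by \eqref{Eq.Sep2}.
\end{proof}

In the following proofs $\beta>0$ is the trace of the unit of the type II$_1$ part of $N$, and $\beta_l=\bbP\{\omega\mid N_\omega\cong M_l(\bbC)\}$.

\begin{proof}[Proof of Theorem~\ref{T.1}]
An arithmetical sentence $\varphi$ can be effectively put in the form $Q_1n_1\dots Q_kn_k\,\theta(\bar n)$, where $\theta$ is quantifier-free in the language $\{\Add,\Mul\}$. Form an effective sentence $\sigma_\varphi$ by replacing $\theta$ with $\Theta_\theta(\bar c)$ and the quantifiers $\exists n_j$ and $\forall n_j$ with
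\[
\sup_{c_j}\min(\val(c_j),\,\cdot\,)\qquad\text{and}\qquad\inf_{c_j}\max(1-\val(c_j),\,\cdot\,),
\]
respectively. Suppose that $M$ is a II$_1$ factor in which all codes are finite. Tuples that are not codes do not affect these quantifiers, and each natural number is the rank of a code with $\val=1$. Lemma~\ref{L.Theta} and induction on the number of quantifiers show that $\sigma_\varphi^M$ is the truth value $[\varphi]\in\{0,1\}$ of $\varphi$. By Lemma~\ref{L.Tenn},
\[
\int\sigma_\varphi^{N_\omega}\,d\bbP(\omega)=\beta\,[\varphi]+\sum_l\beta_l\,\sigma_\varphi^{M_l(\bbC)} .
\]
By Proposition~\ref{P.Fibers}, any oracle that computes $\Th(N)$ computes the left-hand side uniformly in $\varphi$. The numbers $\sigma_\varphi^{M_l(\bbC)}\in[0,1]$ are uniformly computable, by evaluating the quantifiers on finite nets. Fix a finitely supported rational sequence within $\beta/4$ of $(\beta_l)$ in the $\ell_1$-norm. Using it, the oracle approximates $\beta[\varphi]$ to within $\beta/3$, and so decides $\varphi$. Thus every oracle that computes $\Th(N)$ computes $0^{(\omega)}$.

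Since no $0^{(n)}$ computes $0^{(\omega)}$, all assertions of the theorem now follow from Proposition~\ref{P.Levels}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{C.1} and~\ref{C.2}]
Type I algebras have model complete theories by \cite[\S4]{Fa}. In a model complete theory every formula is a uniform limit of existential ones (\cite[\S2.4]{FJP}). Proposition~\ref{P.Levels}\eqref{1.Levels} and Theorem~\ref{T.1} give the other two implications of Corollary~\ref{C.1}.

By \cite[Corollary~2.4]{FGHS}, a complete $\forall\exists$-axiomatizable theory of $R^\cU$-embeddable II$_1$ factors has to be $\Th(R)$. Theorem~\ref{T.1} excludes this theory, and Corollary~\ref{C.2} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.2}]
Let $\psi_i$ be the $K$-sentence `$|I|>i$ and $A^I(\num i)$', and let $\sigma_i=\sup_c\min(\val(c),\psi_i^*(c))$. If $i\in A$, then a large standard code shows that $\sigma_i=1$ in every II$_1$ factor. If $i\in B$, then $\sigma_i=0$ in every algebra by \eqref{Eq.Sep2}. So $\int\sigma_i^{N_\omega}\,d\bbP$ is at least $\beta$ for $i\in A$ and is $0$ for $i\in B$. By Proposition~\ref{P.Fibers}, if $\Th(N)$ were computable then a computable set would separate $A$ from $B$.

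For the second assertion, let $p$ and $R\subseteq pN$ be as at the end of \S\ref{S.QR}. Take the standard tuple of size $m=i+1$ in $M_{2^{6m}}(\bbC)\subseteq R$, add $1-p$ to each of its unitaries, and call the result $c_i$. Its matrix entries are $0$ and $\pm1$, and they are computable from $i$. In almost every II$_1$ fiber $c_i(\omega)$ is a standard code of rank $i$, and in the other fibers it does not depend on $i$. By Lemma~\ref{L.Theta} there is a constant $\gamma$ such that $\int\Theta_A^{N_\omega}(c_i(\omega))\,d\bbP$ equals $\gamma+\beta$ for $i\in A$ and $\gamma$ for $i\in B$.

Suppose that an expansion as in the statement eliminates quantifiers. By Proposition~\ref{P.Fibers}, there is a quantifier-free formula $\psi$ of the expanded language such that $\psi(c_i)$ is within $\beta/4$ of this integral for all $i$. The formula $\psi$ is a continuous function of finitely many traces and new predicates, evaluated at $*$-polynomials. Approximate this function by a rational polynomial, and approximate $\beta$ and the coefficients of the $*$-polynomials by rationals and Gaussian rationals. By uniform continuity, the sequence $(\psi(c_i))_i$ is a uniform limit of computable sequences of rationals. A sufficiently close one separates $A$ from $B$, a contradiction.
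\end{proof}

\section{Proofs of Propositions~\ref{P.Levels} and~\ref{P.Fibers}}\label{S.Proofs}

In this section variables again range over the unit ball.

\begin{proof}[Proof of Proposition~\ref{P.Levels}]
\eqref{1.Levels} Suppose that $M$ agrees with $N$ on sentences of level $n+2$. We claim that every formula is a uniform limit of formulas of level $n$, simultaneously in $M$ and in $N$. The proof is by induction on formulas, and only the quantifier step needs an argument. If $\psi(\bar x,y)$ has level $n$ and $\varepsilon>0$, choose $\psi'(\bar x)$ of level $n$ such that the sentence $\sup_{\bar x}|\inf_y\psi-\psi'|$ has value less than $\varepsilon$ in $N$. This sentence has level $n+2$, so it has the same value in $M$. The case of $\sup_y$ is the same. Applying the claim to sentences shows that $M$ and $N$ are elementarily equivalent.

\eqref{2.Levels} Quantifiers can be evaluated on the dense set of averages $(g_k+g_l)/2$. Effective quantifier-free formulas are uniformly computable on this set. The supremum and infimum of a bounded sequence of reals computable from an oracle are uniformly computable from its jump. By induction, $0^{(n)}$ computes the values of effective formulas of level $n$ on this set, uniformly in $n$. This proves the first assertion.

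Let $T$ consist of the axioms for tracial von Neumann algebras, which form a computable list (\cite{FHS}), and all conditions $a\leq\sigma\leq b$ where $\sigma$ is an effective sentence of level $n$ and $a<\sigma^N<b$ are rationals. Then $T$ is computably enumerable in $0^{(n)}$. The completeness theorem of \cite{BP} says that the supremum of the values of a sentence in the models of $T$ is the infimum of its upper bounds provable from $T$. If $\Th(N)$ is axiomatizable at level $n$, then all models of $T$ are elementarily equivalent to $N$. So $0^{(n)}$ computes $\sigma^N$, for any effective $\sigma$, by enumerating the provable upper bounds for $\sigma$ and $-\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.Fibers}]
By approximating the square root with piecewise linear functions, we may assume at a cost of $\varepsilon$ that all atomic subformulas of $\varphi$ have the form $\re\tau(P)$. We may also assume that $\varphi$ is built from these using only rational linear combinations, $\max(\cdot,0)$, and $\sup$. By recursion we define an effective formula $\varphi^\sharp(z,\bar x)$ such that for every central contraction $z$ in $N$
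\[
(\varphi^\sharp)^N(z,\bar a)=\int|z(\omega)|^2\varphi^{N_\omega}(\bar a(\omega))\,d\bbP(\omega).
\]
Then $\tilde\varphi(\bar x)=\varphi^\sharp(1,\bar x)$ is as required.

For $\re\tau(P)$ take $\re\tau(z^*zP)$, and let $\sharp$ commute with linear combinations. Let $(\sup_y\varphi)^\sharp=\sup_y\varphi^\sharp$. This is correct because near-maximizers in the fibers can be chosen measurably among the $(g_k(\omega)+g_l(\omega))/2$. Finally, $\int|z|^2\max(\varphi,0)\,d\bbP$ is the supremum of $\varphi^\sharp(zy,\bar x)$ over central contractions $y$. The center-valued trace of any contraction $y$ is a central contraction in the closed convex hull of the unitary conjugates of $y$. It is thus within $\sup_w\|[y,w]\|_2$ of $y$. If $L$ is a Lipschitz constant for $\varphi^\sharp$, we can therefore take
\[
\max(\varphi,0)^\sharp=\sup_y\bigl(\varphi^\sharp(zy,\bar x)-L\sup_w\|[y,w]\|_2\bigr).\qedhere
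\]
\end{proof}

\section{Concluding remarks}\label{S.Concluding}

If all formulas of level $n+1$ are uniform limits of formulas of level $n$, then by induction so are all formulas. For $N$ as in Theorem~\ref{T.1} the hierarchy is therefore strict at every step. By the Stone--Weierstrass theorem and countable saturation, for every $n$ there are two tuples in $N^\cU$ that agree on all formulas of level $n$ but not on all formulas of level $n+1$.

The proof of Theorem~\ref{T.1} relativizes. Suppose that the traces of the $*$-monomials in the generators are computable from an oracle $Z$. Lemma~\ref{L.Tenn} holds provided that $Z$ computes no set separating $A$ from $B$, and Proposition~\ref{P.Levels}\eqref{2.Levels} holds with the jumps of $Z$. If moreover no $Z^{(n)}$ computes $0^{(\omega)}$, then $\Th(N)$ is not axiomatizable at any level. Some assumption is necessary for the last sentence of Theorem~\ref{T.1}, as the following shows.

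\begin{proposition}\label{P.Low}
There is a II$_1$ factor whose theory is computable from $0^{(1)}$.
\end{proposition}

\begin{proof}
The class of II$_1$ factors has a computable axiomatization (\cite{FHS}). By the completeness theorem, $0^{(1)}$ decides whether finitely many conditions $a\leq\sigma\leq b$, with $\sigma$ effective and $a,b$ rational, are consistent with it. Enumerate the pairs $(\sigma,k)$. At the step $(\sigma,k)$, cover the range of $\sigma$ by finitely many closed rational intervals of length $2^{-k}$, and confine $\sigma$ to the first one consistent with the earlier choices. By compactness, some II$_1$ factor satisfies all the chosen conditions.
\end{proof}

We have not been able to remove computable presentability from the other assertions of Theorem~\ref{T.1}. By Proposition~\ref{P.Low}, this cannot be done by showing that the theory computes true arithmetic.

\begin{question}
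Is there a II$_1$ factor whose theory admits reduction of quantifiers to some level? Can an ultraproduct of matrix algebras be such a factor?
\end{question}

Farah's conjecture on model completeness also remains open in full generality. By \cite{FJP} and Theorem~\ref{T.1}, if a II$_1$ factor $N$ is a counterexample, then $M_2(N)$ does not embed into $N^\cU$ and no model of $\Th(N)$ is computably presentable.

\end{document}
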